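\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fas}{\textsc{Feedback Arc Set}}
\newcommand{\dfvs}{\textsc{Directed Feedback Vertex Set}}
\newcommand{\vmc}{\textsc{Vertex Multicut}}
\newcommand{\dksh}{\ensuremath{\mathsf{D}k\mathsf{SH}}}
\newcommand{\gap}{\ensuremath{\mathsf{GapD}k\mathsf{SH}}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\hit}{\mathsf{hit}}
\newcommand{\Val}{\mathsf{Val}}
\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\Piv}{\mathsf{Piv}}
\newcommand{\Var}{\mathrm{Var}}
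\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\title{Nearly Tight Hardness for Feedback Arc Set via Biased CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \fas, one deletes as few arcs as possible from a digraph to make it acyclic. An $O(\log n\log\log n)$-approximation has been known since the work of Seymour in 1995. Every constant factor has been ruled out, but the correct order of the approximation ratio has remained open.

We determine this ratio up to a factor of $(\log n)^{o(1)}$. For every $\epsilon>0$, we show that \fas\ and \dfvs\ have no polynomial time $(\log n)^{1-\epsilon}$-approximation, unless $\mathsf{NP}$ has randomized subexponential time algorithms. The same bound holds for undirected \vmc, where it nearly matches the known $O(\log n)$-approximation.

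Our starting point is \textsc{Densest}-$k$-\textsc{SubHypergraph} with constant bias, which Ghoshal and Lee identified as the hard core of biased CSPs. We show that any constant gap for this problem, however small, can be turned into a $(\log n)^{1-\epsilon}$ gap for the above problems in quasi-polynomial time. The reduction is elementary, and our theorems follow by applying it to Khot's quasi-random PCP. Applying it to the recently announced hard instances of \textsc{Uniform Sparsest Cut} weakens the assumption to $\mathsf{NP}\not\subseteq\mathsf{DTIME}(2^{\mathrm{polylog}(n)})$.
\end{abstract}

\tableofcontents

\section{Introduction}

Given a digraph, \fas\ asks for a smallest set of arcs that meets every directed cycle. Equivalently, it asks for an ordering of the vertices with the fewest backward arcs. The vertex deletion version, \dfvs, has the same approximability, and both appear on Karp's original list of $\mathsf{NP}$-complete problems~\cite{Kar72}. Leighton and Rao~\cite{LR99} gave an $O(\log^2 n)$-approximation. Seymour's bound on the integrality gap of the cycle covering LP~\cite{Sey95}, made algorithmic by Even, Naor, Schieber and Sudan~\cite{ENSS98}, improved this to $O(\log n\log\log n)$.

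The lower bounds are much weaker. Guruswami, Manokaran and Raghavendra~\cite{GMR08} excluded every constant factor under the Unique Games Conjecture (UGC). A recent manuscript of OpenAI~\cite{OAI26a} obtains this from $\mathsf{P}\ne\mathsf{NP}$, and explicitly leaves the growth rate of the ratio undetermined. This leads to the following question.

\begin{itemize}
\item[$\triangleright$] \emph{Is a logarithmic loss necessary for \fas, or can it be approximated within $\sqrt{\log n}$, or even $\log\log n$?}
\end{itemize}

We approach this question through biased CSPs. Ghoshal and Lee~\cite{GL22} showed that the approximability of every Boolean CSP with a bias constraint is governed by one problem, \textsc{Densest}-$k$-\textsc{SubHypergraph} (\dksh) with $k=\mu|V|$ for a constant $\mu$. They proved its hardness using a test whose queries all share one noise pattern, so that the intended solution pays for the noise once, and not once per query. \fas\ has no bias constraint, and its algorithms lose a factor that grows with $n$. Still, one can ask whether the same problem explains its difficulty.

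\begin{itemize}
\item[$\triangleright$] \emph{Can a constant gap for constant bias \dksh\ be converted into the optimal gap for a problem with no global constraint?}
\end{itemize}

\subsection{Our Main Results}

We answer both questions, up to a factor of $(\log n)^{o(1)}$. Throughout, $n$ is the number of vertices and logarithms are to base $2$.

\begin{theorem}\label{thm:fas}
Assume $\mathsf{NP}\not\subseteq\bigcap_{\zeta>0}\mathsf{BPTIME}(2^{n^\zeta})$. Then for every $\epsilon>0$, neither \fas\ nor \dfvs\ has a polynomial time $(\log n)^{1-\epsilon}$-approximation, even on unweighted digraphs.
\end{theorem}

In \vmc, we are given an undirected graph and a list of terminal pairs, and we must delete as few vertices as possible so that no pair stays connected. Region growing gives an $O(\log n)$-approximation~\cite{GVY96,GVY04}. This too is nearly optimal.

\begin{theorem}\label{thm:vmc}
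Under the same assumption, for every $\epsilon>0$, unweighted \vmc\ has no polynomial time $(\log n)^{1-\epsilon}$-approximation. This holds whether or not terminals may be deleted.
\end{theorem}

\textbf{The Reduction from \dksh.} Both theorems come from one unconditional reduction. The problem $\gap(\mu,\mu',c,s)$ asks whether some vertex set of relative weight at most $\mu$ induces at least a $c$ fraction of the hyperedges, or every set of relative weight at most $\mu'$ induces at most an $s$ fraction (Definition~\ref{def:gap}).

\begin{theorem}\label{thm:redn}
For every $\epsilon\in(0,1)$ there is a constant $C$, depending only on $\epsilon$, with the following property. Fix rationals $0<\mu<\mu'<1$ and $0<s<c<1$, and one of the three problems above. There is a deterministic algorithm that maps an instance $H$ of $\gap(\mu,\mu',c,s)$ of sufficiently large size $N$, in time $2^{O((\log N)^C)}$, to an unweighted $n$-vertex instance $I$ of that problem and a number $\tau>0$ such that
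\[
\textnormal{\bf YES Case: }\ \Opt(I)\le\tau,
\qquad\qquad
\textnormal{\bf NO Case: }\ \Opt(I)>(\log n)^{1-\epsilon}\,\tau .
\]
\end{theorem}

The only hardness result used for Theorems~\ref{thm:fas} and~\ref{thm:vmc} is Khot's quasi-random PCP~\cite{Kho06}, and the subexponential assumption comes from its size. A polynomial size starting point is given by OpenAI's reduction to \textsc{Uniform Sparsest Cut}~\cite{OAI26b}, in the form extracted by Bonnet~\cite[Lemma 3]{Bon26} and restated here as Theorem~\ref{thm:usc}.

\begin{corollary}\label{cor:qp}
Given Theorem~\ref{thm:usc}, the conclusions of Theorems~\ref{thm:fas} and~\ref{thm:vmc} hold for deterministic algorithms assuming only $\mathsf{NP}\not\subseteq\mathsf{DTIME}(2^{\mathrm{polylog}(n)})$.
\end{corollary}

\begin{remark}
We state Corollary~\ref{cor:qp} separately because \cite{OAI26b,Bon26} are recent preprints. Nothing else in this paper depends on them. Our reduction takes quasi-polynomial time, so we make no claim under $\mathsf{P}\neq\mathsf{NP}$ alone. We also make no claim about the edge version of \textsc{Multicut}.
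\end{remark}

\subsection{Related Works}

\textbf{Feedback Sets.} Svensson~\cite{Sve13}, building on the subcube test of Bansal and Khot~\cite{BK09}, gave a second proof of the UGC based hardness, and Guruswami and Lee~\cite{GuL16} simplified it. We use Svensson's division of the digraph into protected vertices and deletable test vertices. The closest construction to ours is that of~\cite{OAI26a}. Its protected vertices are integer valued functions ordered pointwise, and its tests have wildcard positions. Our digraph shares both features. The analysis in~\cite{OAI26a} goes through $2$-to-$1$ games, Ramsey's theorem and Friedgut's junta theorem, with parameters that are very large functions of the gap. We need the logarithm of the instance size to be almost linear in the gap, and so we use a different outer problem and a different soundness argument.

\textbf{Multicut.} Chawla, Krauthgamer, Kumar, Rabani and Sivakumar~\cite{CKKRS06} excluded every constant factor under the UGC, a proof of which has now been announced~\cite{OAI26c}. They also obtained a factor of $\Omega(\sqrt{\log\log n})$ from a quantitative strengthening of the conjecture. These bounds carry over to the vertex version.

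\textbf{\dksh\ and Bipartite Expansion.} Apart from~\cite{Kho06,GL22}, hardness results in the constant bias regime were proved by Khot and Saket~\cite{KS16} using quasi-random PCPs, and by Manurangsi~\cite{Man17} under the Small Set Expansion Hypothesis. Chuzhoy, Makarychev, Vijayaraghavan and Zhou~\cite{CMVZ12} used tensor products to amplify bipartite expansion gaps, with a loss in the size threshold. Lemma~\ref{lem:tensor} is a lossless statement in the same spirit. Detecting a set of volume $\delta$ with tuples of length about $1/\delta$ is an idea of Raghavendra and Steurer~\cite{RS10}, which is also central to~\cite{RST12,GL22}. Our analytic tool is a form of the isoperimetric inequality of Margulis~\cite{Mar74} and Talagrand~\cite{Tal93}.

\section{Overview: Gap Amplification for \dksh}

This section and the next are informal. We view a hypergraph from the side of its hyperedges. Let $L$ be the set of hyperedges, and let $U\subseteq L$ consist of those that contain a random vertex. For $X\subseteq L$, the probability $\hit(X)$ that $U$ meets $X$ is the fraction of vertices covered by $X$. So \dksh\ asks for a large set that the random set $U$ rarely meets.

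We want to reach the following gap, for a large parameter $K$ and a small constant $\theta$. In the YES case, some set of volume $1/K$ is met with probability only $K^{-1+\theta}$. In the NO case, every set of volume $1/\mathrm{poly}(K)$ is met with probability $K^{-O(\theta)}$.

\textbf{A Multiplicative Quantity.} The minimum of $\hit(X)/\sqrt{\vol(X)}$ multiplies under tensor products. By mixing $U$ with two trivial random sets, we force this minimum to be attained near the one volume at which \dksh\ has a gap. Tensor powers then make the gap in this quantity as large as we like.

\textbf{Using Isoperimetry.} Next we pass to tuples of length $\ell$. The square root above is the same one that appears in Talagrand's inequality. In the NO case, this lets us bound how many copies of $U$ must be added to $3\ell$ random points before their union contains a tuple from a given dense family. In the YES case, that many copies still miss the intended set almost always. This gives the desired gap for constant $K$, and a second tensor power gives it for large $K$.

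\section{Overview: Hardness of \fas}

\subsection{Choice of Dictatorship Test}

Our gadget has $R\approx K$ coordinates and size $2^{R^{1+O(\theta)}}$, and the intended solution deletes about a $1/R$ fraction of the tests. We therefore need that any order has a pivotal coordinate at a \emph{constant} fraction of the points. Reading one Boolean function off a prefix of the order does not give this. That function could be a majority, which has a pivotal coordinate at only about a $1/\sqrt R$ fraction of its inputs.

Instead, we compare each point $x$ with its own shift along the diagonal. We show that in any monotone order on a grid of side $O(R^2)$, at least half of the points have a coordinate which, when raised to the top, outweighs raising all coordinates by $2$ (Lemma~\ref{lem:grid}). The reason is that a monotone function of one variable crosses any given level only once.

\subsection{Composing with the Outer Verifier}

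A protected vertex places integer heights on about $R$ elements of $L$. The intended order sorts these vertices by the largest height on the hidden set. A test picks such a vertex and a random set $U$. It checks that changing the heights on $U$, in any way, has less effect than raising all the existing heights by $1$. As in the test of~\cite{GL22}, all the queries share the same noise, here the set $U$. The intended solution thus pays for a single event, namely that $U$ meets the hidden set.

For soundness, a test must be deleted as soon as $U$ contains one pivotal element. There is a mismatch to repair. The grid lemma finds a pivotal element among those already present, whereas $U$ typically contains only fresh elements. We handle this by swapping the present element for a fresh one and then swapping it back (Lemma~\ref{lem:exchange}).

\part{Gap Amplification}

\section{Preliminaries}

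We write $[q]=\{1,\dots,q\}$ and $\one$ for the all ones vector. For a tuple $A$, we write $A^{i\to a}$ for $A$ with its $i$th entry replaced by $a$.

\subsection{Densest SubHypergraph}

A hypergraph $H=(V,E,w)$ has a nonempty multiset $E$ of hyperedges and positive integer vertex weights $w$ written in unary. For $Y\subseteq V$, the \emph{relative weight} of $Y$ is $w(Y)/w(V)$, and $\Val(Y)$ is the fraction of hyperedges contained in $Y$.

\begin{definition}[$\gap(\mu,\mu',c,s)$]\label{def:gap}
Let $0<\mu<\mu'<1$ and $0<s<c<1$ be fixed rationals. Given $H$, distinguish between:
\begin{itemize}
\item \textbf{YES Case.} Some $Y\subseteq V$ of relative weight at most $\mu$ has $\Val(Y)\ge c$.
\item \textbf{NO Case.} Every $Y\subseteq V$ of relative weight at most $\mu'$ has $\Val(Y)\le s$.
\end{itemize}
\end{definition}

We state Khot's PCP as a hypergraph, with the proof bits as vertices and the query sets as hyperedges.

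\begin{theorem}[Khot~\cite{Kho06}]\label{thm:khot}
For every $\zeta>0$ there are an integer $d$, constants $0<s_0<c_0<1$, and a bounded error randomized reduction with the following property. It maps a SAT formula of size $m$, in time $2^{O(m^\zeta)}$, to a hypergraph with unit vertex weights and hyperedges of size at most $d$. If the formula is satisfiable, some set $Y$ of half the vertices has $\Val(Y)\ge c_0$. Otherwise every set $Y$ of half the vertices has $\Val(Y)\le s_0$.
\end{theorem}

Khot obtains $c_0=(1-O(1/d))2^{-(d-1)}$ and $s_0=2^{-d}+2^{-20d}$. We only use $s_0<c_0$.

\subsection{Hitting Systems}

\begin{definition}
A \emph{hitting system} $\cH=(L,(U_b)_{b\in B})$ consists of a finite nonempty ground set $L$ and a finite nonempty list of subsets of $L$, with repetitions allowed. Its \emph{size} is $|L|+|B|$. We write $U\sim\cH$ for $U_b$ with $b\in B$ uniform. For $X\subseteq L$, let
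\[
\vol(X):=|X|/|L|,\qquad\qquad \hit(X):=\Pr_{U\sim\cH}[U\cap X\ne\emptyset].
\]
The system is \emph{$(\kappa,\theta)$-expanding} if $\hit(X)\ge\kappa\cdot\vol(X)^\theta$ for every $X\subseteq L$.
\end{definition}

We describe a system by describing its random set. The list is obtained by enumerating the random choices, so all our constructions are deterministic. In particular, a mixture of boundedly many systems with fixed rational probabilities is a system of polynomial size.

The \emph{tensor product} $\cH\otimes\cH'$ has ground set $L\times L'$ and random set $U\times U'$, where $U\sim\cH$ and $U'\sim\cH'$ are independent. On product sets, both $\vol$ and $\hit$ multiply.

\subsection{Isoperimetry}

For a monotone function $g:2^L\to\{0,1\}$ and $P\subseteq L$, let
\[
\partial g(P):=\{a\in L : g(P)=0 \text{ and } g(P\cup\{a\})=1\}.
\]
The next lemma is a variant of Talagrand's inequality~\cite{Tal93}. We need this particular dependence on small $p$, so we include a proof in Appendix~\ref{app:iso}.

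\begin{lemma}\label{lem:iso}
Let $P$ contain each element of $L$ independently with probability $p\in(0,1)$. Every monotone $g:2^L\to\{0,1\}$ satisfies
\[
\Ex\Big[\sqrt{|\partial g(P)|}\Big]\ \ge\ \sqrt{\frac{1-p}{p}}\cdot\Var[g(P)].
\]
\end{lemma}

\section{From \dksh\ to Hitting Systems}

Fix $\mu,\mu',c,s$, and let $H$ be an instance of $\gap(\mu,\mu',c,s)$ of size $N$. This section proves the following theorem. Implicit constants may depend on $\mu,\mu',c,s$ and $\theta$.

\begin{theorem}\label{thm:amp}
Let $1/\theta$ be a fixed positive integer. Given $H$ and $K=16^{t/\theta}$ for a positive integer $t$, one can construct a hitting system in time $N^{O(\log K)}$ such that:
\begin{itemize}
\item \textbf{Completeness.} In the YES case, some $S$ has $\vol(S)\ge1/K$ and $\hit(S)\le K^{\theta-1}$.
\item \textbf{Soundness.} In the NO case, every $X$ has $\hit(X)\ge(\vol(X)/K)^\theta$.
\end{itemize}
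\end{theorem}

\subsection{Tensor Products}

\begin{lemma}\label{lem:tensor}
Let $0<\theta\le1$. If $\cH$ is $(\kappa,\theta)$-expanding and $\cH'$ is $(\kappa',\theta)$-expanding, then $\cH\otimes\cH'$ is $(\kappa\kappa',\theta)$-expanding.
\end{lemma}
\begin{proof}
Fix $X\subseteq L\times L'$. For $a\in L$, let $X_a=\{a':(a,a')\in X\}$ and $g(a)=\vol(X_a)^\theta$. If $a\in U$ and $U'$ meets $X_a$, then $U\times U'$ meets $X$. So for fixed $U$, the product meets $X$ with probability at least $\kappa'\max_{a\in U}g(a)$, where an empty maximum is $0$. Taking norms under the uniform probability measure on $L$,
\[
\Ex_U\Big[\max_{a\in U}g(a)\Big]=\int_0^\infty\hit(\{g>y\})\,dy
\ \ge\ \kappa\int_0^\infty\big\|1_{\{g>y\}}\big\|_{1/\theta}\,dy
\ \ge\ \kappa\|g\|_{1/\theta}=\kappa\cdot\vol(X)^\theta .
\]
The second inequality is the triangle inequality, applied to $g=\int_0^\infty 1_{\{g>y\}}\,dy$.
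\end{proof}

\subsection{From One Bias to All Volumes}

\begin{lemma}\label{lem:local}
There are constants $0<\kappa_0<\kappa_1$ with $\kappa_0\sqrt c<1$, and a polynomial time construction of a system $\cH_1$ on a ground set of size at least $6/c$, such that:
\begin{itemize}
\item In the YES case, some $S$ has $\vol(S)=c$ and $\hit(S)\le\kappa_0\sqrt c$.
\item In the NO case, $\cH_1$ is $(\kappa_1,1/2)$-expanding.
\end{itemize}
\end{lemma}
\begin{proof}
Repeat every hyperedge the same constant number of times, so that $c|E|$ is an integer and at least $6$. Let $\cH_0$ have ground set $E$. Its random set consists of the hyperedges containing a vertex drawn proportionally to $w$. Then $\hit_0(X)$ is the relative weight of the vertices covered by $X$. In the YES case, some $S$ of volume exactly $c$ has $\hit_0(S)\le\mu$. In the NO case, $\vol(X)>s$ implies $\hit_0(X)>\mu'$.

Fix $c'$ with $c<c'<c(\mu'/\mu)^2$. The function $v\mapsto c/\sqrt v+\sqrt v$ strictly decreases up to $v=c$, where it equals $2\sqrt c$, and strictly increases afterwards. So there is a constant $\xi>0$ such that it is at least $2\sqrt c+\xi$ for all positive $v\notin(s,c']$. Fix a rational $\omega>0$ with $\omega\mu'/\sqrt{c'}\le\xi$, and let $Z=c+1+\omega$.

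The random set of $\cH_1$ is all of $E$ with probability $c/Z$, a uniform singleton with probability $1/Z$, and a sample from $\cH_0$ with probability $\omega/Z$. For a nonempty $X$ of volume $v$,
\begin{equation}\label{eq:ratio}
\frac{\hit_1(X)}{\sqrt v}=\frac1Z\left(\frac c{\sqrt v}+\sqrt v+\omega\,\frac{\hit_0(X)}{\sqrt v}\right).
\end{equation}
Set
\[
\kappa_0:=\frac1Z\left(2\sqrt c+\frac{\omega\mu}{\sqrt c}\right),\qquad\qquad
\kappa_1:=\frac1Z\left(2\sqrt c+\frac{\omega\mu'}{\sqrt{c'}}\right).
\]
The choice of $c'$ gives $\kappa_0<\kappa_1$, and $\kappa_0\sqrt c=(2c+\omega\mu)/Z<1$. The YES case follows from~\eqref{eq:ratio}. In the NO case, if $v\in(s,c']$ then $\hit_0(X)>\mu'$, and so \eqref{eq:ratio} is at least $\kappa_1$. For other $v$ it is at least $(2\sqrt c+\xi)/Z\ge\kappa_1$.
\end{proof}

\subsection{Passing to Tuples}

\begin{lemma}\label{lem:tuples}
For all constants $\sigma,\delta\in(0,1/2]$, one can construct a system $\cH_2$ in polynomial time such that:
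\begin{itemize}
\item In the YES case, some $S'$ has $\vol(S')\ge\sigma$ and $\hit(S')\le10\sigma$.
\item In the NO case, every $X$ with $\vol(X)\ge\delta$ has $\hit(X)\ge1/2$.
\end{itemize}
\end{lemma}
\begin{proof}
For a positive integer $t$, put
\[
v:=c^t,\qquad \ell:=\lceil 2\sigma/v\rceil,\qquad m:=\big\lceil 8\sqrt\ell/(\delta\kappa_1^t)\big\rceil .
\]
For large $t$ we have $\ell\ge8$ and $2\sigma\le\ell v\le3\sigma$, and also
\begin{equation}\label{eq:cheap}
m\,\kappa_0^t\sqrt v\ \le\ (\kappa_0\sqrt c)^t+\frac{8\sqrt{3\sigma}}{\delta}\Big(\frac{\kappa_0}{\kappa_1}\Big)^t\ \le\ \sigma .
\end{equation}
Fix such a constant $t$. Let $\cH=\cH_1^{\otimes t}$, and let $L$ be its ground set. Note that $|L|\ge6/v\ge4\ell$.

The ground set of $\cH_2$ is $L^\ell$. To sample its random set, draw $a_1,\dots,a_{3\ell}\in L$ uniformly and $U_1,\dots,U_m\sim\cH$, all independently, and output
\[
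W^\ell,\qquad\text{where}\qquad W:=\{a_1,\dots,a_{3\ell}\}\cup U_1\cup\dots\cup U_m .
\]
Since $t,\ell,m$ are constants, $\cH_2$ can be written down in polynomial time.

\textbf{Completeness.} The $t$th power of the set from Lemma~\ref{lem:local} is a set $S\subseteq L$ with $\vol(S)=v$ and $\hit(S)\le\kappa_0^t\sqrt v$. Let $S'$ consist of the tuples with an entry in $S$. Then $\vol(S')\ge1-e^{-2\sigma}\ge\sigma$. The set $W^\ell$ meets $S'$ only if $W$ meets $S$. By~\eqref{eq:cheap}, this has probability at most $3\ell v+\sigma\le10\sigma$.

\textbf{Soundness.} By Lemma~\ref{lem:tensor}, $\cH$ is $(\kappa_1^t,1/2)$-expanding. Fix $X\subseteq L^\ell$ with $\vol(X)\ge\delta$. For $W\subseteq L$, let $f(W)$ indicate that $W^\ell$ meets $X$. This function is monotone.

Extend $a_1,a_2,\dots$ to an infinite independent uniform sequence. Let $\Lambda$ be an independent Poisson variable with mean $2\ell$, and let $P=\{a_1,\dots,a_\Lambda\}$. Then $P$ contains each element independently with probability $p=1-e^{-2\ell/|L|}\le2\ell/|L|\le1/2$. By Chebyshev's inequality, $\Pr[\ell\le\Lambda\le3\ell]\ge1-2/\ell\ge3/4$. In particular,
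\[
\Ex[f(P)]\ \ge\ \Pr[\Lambda\ge\ell]\cdot\Pr[(a_1,\dots,a_\ell)\in X]\ \ge\ \delta/2 .
\]
We add the sets $U_j$ one at a time, and track $z_j:=\Ex[f(P\cup U_1\cup\dots\cup U_j)]$. Fix $U_1,\dots,U_j$, and let $g(P)=f(P\cup U_1\cup\dots\cup U_j)$. This function is monotone, and its mean $\bar g$ is at least $\delta/2$. Adding $U_{j+1}$ changes the value from $0$ to $1$ whenever $U_{j+1}$ meets $\partial g(P)$. By Lemma~\ref{lem:iso} and the bound $(1-p)/p\ge|L|/(4\ell)$, this happens with probability
\[
\Ex_P\big[\hit(\partial g(P))\big]\ \ge\ \kappa_1^t\,\Ex_P\Big[\sqrt{\vol(\partial g(P))}\Big]
\ \ge\ \frac{\kappa_1^t}{2\sqrt\ell}\,\bar g(1-\bar g)\ \ge\ \frac{\delta\kappa_1^t}{4\sqrt\ell}\,(1-\bar g).
\]
Averaging over $U_1,\dots,U_j$ gives $1-z_{j+1}\le(1-z_j)\exp(-\delta\kappa_1^t/(4\sqrt\ell))$. By the choice of $m$, we get $z_m\ge1-e^{-2}\ge3/4$. Finally, $P\subseteq\{a_1,\dots,a_{3\ell}\}$ whenever $\Lambda\le3\ell$, so $\hit(X)\ge z_m-1/4\ge1/2$.
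\end{proof}

\subsection{Proof of Theorem~\ref{thm:amp}}

Apply Lemma~\ref{lem:tuples} with $\sigma=16^{-1/\theta}$ and $\delta=\sigma^{1/\theta}$. Let $\cH_3$ output the whole ground set with probability $\sigma$, and a sample from $\cH_2$ otherwise. We output $\cH_3^{\otimes t}$, where $K=\sigma^{-t}$ and so $K^\theta=16^t$. This takes time $N^{O(t)}=N^{O(\log K)}$.

In the YES case, $\cH_3$ has a set of volume at least $\sigma$ that is met with probability at most $11\sigma$. Its $t$th power has volume at least $1/K$ and is met with probability at most $(11\sigma)^t\le K^{\theta-1}$.

In the NO case, a set of volume at least $\delta$ is met in $\cH_3$ with probability at least $1/2$. A nonempty set of smaller volume is met with probability at least $\sigma=\delta^\theta$. Hence $\cH_3$ is $(1/2,\theta)$-expanding. By Lemma~\ref{lem:tensor}, the output is $(2^{-t},\theta)$-expanding, and $2^{-t}\ge K^{-\theta}$. \qed

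\part{Hardness of Approximation}

\section{Additional Technical Preliminaries}

\textbf{Parameters of the Reduction.} Throughout this part, $R\ge2$ is an integer, and
\[
\Delta:=8R,\qquad q:=64R^2,\qquad Q:=q+\Delta,\qquad \delta:=\frac1{200R^2}.
\]

\subsection{Monotone Functions on the Grid}

Let $f:[Q]^R\to\mathbb R$ be nondecreasing in every coordinate. A point $x\in[Q-2]^R$ is \emph{flat} for $f$ if
\[
f(x^{i\to Q})<f(x+2\cdot\one)\qquad\text{for every } i\in[R].
\]

\begin{lemma}\label{lem:grid}
At most half of the points of $[q]^R$ are flat for $f$.
\end{lemma}
\begin{proof}
Let $x\in[q]^R$ be uniform. We compare two monotone paths from $x$ to $x+\Delta\one$. The first is the staircase
\[
y_i:=x+\Delta(e_1+\dots+e_i),\qquad 0\le i\le R,
\]
where $e_1,\dots,e_R$ are the standard basis vectors. The second is the diagonal. For each of the $4R$ shifts $u\in\{0,2,\dots,\Delta-2\}$, define
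\[
I_u:=\big[f(x+u\one),\ f(x+(u+2)\one)\big),\qquad\qquad \tau_{i,u}:=f\big((x+u\one)^{i\to Q}\big).
\]
The intervals $I_u$ are pairwise disjoint and lie in $[f(y_0),f(y_R))$. If $x+u\one$ is flat, then $\tau_{i,u}\in I_u$ for \emph{every} $i$.

Fewer than $R$ of the intervals contain one of the numbers $f(y_1),\dots,f(y_{R-1})$. Each remaining nonempty interval lies inside $[f(y_{i-1}),f(y_i))$ for some $i$. So, with fewer than $R$ exceptions, every shift $u$ with $x+u\one$ flat has an index $i$ for which the following event holds:
\[
\mathcal E_{i,u}:\qquad f(y_{i-1})\le\tau_{i,u}<f(y_i).
\]

To bound the probability of $\mathcal E_{i,u}$, fix all coordinates of $x$ except $x_i$. This fixes $\tau_{i,u}$. Moreover, there is a nondecreasing $\varphi:[Q]\to\mathbb R$ with $f(y_{i-1})=\varphi(x_i)$ and $f(y_i)=\varphi(x_i+\Delta)$. At most $\Delta$ values of $x_i$ satisfy $\varphi(x_i)\le\tau_{i,u}<\varphi(x_i+\Delta)$, so $\Pr[\mathcal E_{i,u}]\le\Delta/q$. Hence
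\[
\frac1{4R}\sum_u\Pr[x+u\one\text{ is flat}]\ \le\ \frac14+\frac{R\Delta}q .
\]
The total variation distance between $x$ and $x+u\one$ is at most $R\Delta/q=1/8$. Therefore $\Pr[x\text{ is flat}]\le1/4+1/8+1/8=1/2$.
\end{proof}

\subsection{Exchanging Coordinates}

\begin{lemma}\label{lem:exchange}
Suppose each $A\in L^R$ is assigned a set $\Piv(A)\subseteq L$. Call $A$ \emph{good} if $\vol(\Piv(A))<\delta$. There is a family $\cW$ of good tuples, omitting at most $|L|^R/5$ good tuples, such that for every $A\in\cW$ and $i\in[R]$,
\[
\vol\big(\{a\in L:\ A^{i\to a}\in\cW\ \text{ and }\ A_i\notin\Piv(A^{i\to a})\}\big)\ \ge\ \frac1{20R}.
\]
\end{lemma}
\begin{proof}
Let $Y_i(A)$ be the set of $a$ such that $A^{i\to a}$ is good and $A_i\in\Piv(A^{i\to a})$. For independent uniform $A$ and $a$, the entry $A_i$ is uniform and independent of $A^{i\to a}$. Hence $\Ex_A[\vol(Y_i(A))]\le\delta$.

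Start with all good tuples, and discard those with $\vol(Y_i(A))\ge1/(20R)$ for some $i$. By Markov's inequality, this discards at most a $20R^2\delta=1/10$ fraction of $L^R$.

A \emph{line} is a set of the form $\{A^{i\to a}:a\in L\}$. While some line contains at least one but fewer than $|L|/(10R)$ remaining tuples, discard these tuples. There are at most $R|L|^{R-1}$ lines and each is processed at most once. So this discards at most another $1/10$ fraction of $L^R$.

Let $\cW$ be what remains. For $A\in\cW$ and $i\in[R]$, the elements $a$ with $A^{i\to a}\in\cW$ have volume at least $1/(10R)$. Removing $Y_i(A)$ leaves volume at least $1/(20R)$.
\end{proof}

\section{Hardness for \fas}

\begin{theorem}\label{thm:fas-redn}
Given a hitting system $\cH$ of size $M$ and an integer $R\ge2$, one can construct in time $(MR)^{O(R)}$ an unweighted instance $I$ of \dfvs\ and a positive integer $T$ such that:
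\begin{itemize}
\item \textbf{Completeness.} For every nonempty $S\subseteq L$, we have $\Opt(I)\le\big(\hit(S)+e^{-R\cdot\vol(S)}\big)T$.
\item \textbf{Soundness.} If $\beta>0$ and every $X$ with $\vol(X)\ge\delta$ has $\hit(X)\ge\beta$, then $\Opt(I)>\beta T/10$.
\end{itemize}
The same holds for \fas.
\end{theorem}

\subsection{The Test}

A \emph{profile} is a function $F:L\to\{0,1,\dots,Q\}$ with at most $R+1$ nonzero values. We write $F\le F'$ for the pointwise order. For $A\in L^R$ and $x\in[Q]^R$, define the profile
\[
F_{A,x}(a):=\max\{x_i: A_i=a\},
\]
where an empty maximum is $0$. Let $F^{a}_{A,x}$ be the profile obtained from $F_{A,x}$ by setting its value at $a$ to $Q$. The digraph $D$ is described in Figure~\ref{fig:fas}.

\begin{figure}[ht!]
\begin{mdframed}
\textbf{Input.} A hitting system $\cH=(L,(U_b)_{b\in B})$.

\textbf{Vertex Set.} There is a vertex for every profile, and a \emph{test} vertex for every triple $(A,x,b)\in L^R\times[q]^R\times B$.

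\textbf{Order Arcs.} There is an arc $F\to F'$ for all distinct profiles with $F\le F'$.

\textbf{Test Arcs.} The test $(A,x,b)$ has
\begin{itemize}
\item an arc from every profile $F$ such that $F(a)\le F_{A,x}(a)$ for all $a\notin U_b$;
\item an arc to the profile $F_{A,x+\one}$.
\end{itemize}
\end{mdframed}
\caption{The digraph $D$}\label{fig:fas}
\end{figure}

Let $T$ be the number of tests. Let $\Opt_0$ be the least number of \emph{tests} whose deletion makes $D$ acyclic. The order arcs alone form no cycle, so $\Opt_0\le T$. We first prove both bounds for $\Opt_0$.

\subsection{Completeness Analysis}

Fix a nonempty $S\subseteq L$. Delete the test $(A,x,b)$ if $U_b$ meets $S$, or if no entry of $A$ lies in $S$. This deletes at most a $\hit(S)+e^{-R\cdot\vol(S)}$ fraction of the tests.

Give each profile the height $h(F):=\max_{a\in S}F(a)$. Order arcs do not decrease the height. Now consider a path $F\to(A,x,b)\to F_{A,x+\one}$ through a surviving test. Since $U_b$ misses $S$, we have $h(F)\le h(F_{A,x})$. Since $A$ has an entry in $S$, we have $h(F_{A,x+\one})=h(F_{A,x})+1$. So passing through a test strictly increases the height. A surviving cycle would therefore consist only of order arcs, which is impossible.

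\subsection{Soundness Analysis}

Suppose, for a contradiction, that deleting at most $\beta T/10$ tests makes $D$ acyclic. Let $\pi(F)$ be the position of the profile $F$ in a topological order of the remaining digraph. The order arcs give
\begin{equation}\label{eq:mono}
F\le F'\quad\Longrightarrow\quad\pi(F)\le\pi(F').
\end{equation}
In particular, for every $A\in L^R$, the function $f_A(x):=\pi(F_{A,x})$ is nondecreasing on $[Q]^R$.

For $(A,x)\in L^R\times[q]^R$, define the set of \emph{pivotal} elements
\[
\Piv(A,x):=\big\{a\in L:\ \pi(F^a_{A,x})\ge\pi(F_{A,x+\one})\big\}.
\]
Call $(A,x)$ \emph{good} if $\vol(\Piv(A,x))<\delta$, and \emph{bad} otherwise.

\begin{claim}\label{cl:good}
At most a $1/10$ fraction of the pairs $(A,x)$ are bad.
\end{claim}
\begin{proof}
If $a\in U_b$, then $D$ contains the path $F^a_{A,x}\to(A,x,b)\to F_{A,x+\one}$. So the test $(A,x,b)$ must have been deleted whenever $U_b$ meets $\Piv(A,x)$. For a bad pair, this holds for at least a $\beta$ fraction of the indices $b$. Since at most a $\beta/10$ fraction of all tests were deleted, the claim follows.
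\end{proof}

For each $x\in[q]^R$, let $\cW_x$ be the family given by Lemma~\ref{lem:exchange} for the assignment $A\mapsto\Piv(A,x)$.

\begin{claim}\label{cl:flat}
Suppose that $x$ and $x+\one$ lie in $[q]^R$, that $A\in\cW_x$, and that $(A,x+\one)$ is good. Then $x$ is flat for $f_A$.
\end{claim}
\begin{proof}
Fix $i\in[R]$. By Lemma~\ref{lem:exchange}, the elements $a$ with $A_i\notin\Piv(A^{i\to a},x)$ have volume at least $1/(20R)>\delta$. So one of them also satisfies $a\notin\Piv(A,x+\one)$. Fix this $a$, and let $A'=A^{i\to a}$.

The tuples $A$ and $A'$ agree outside position $i$. This gives the pointwise inequalities
\[
F^{A_i}_{A,x}\le F^{A_i}_{A',x}\qquad\text{and}\qquad F_{A',x+\one}\le F^a_{A,x+\one},
\]
even if some entries repeat. Also $F_{A,x^{i\to Q}}=F^{A_i}_{A,x}$. Hence
\[
f_A(x^{i\to Q})=\pi(F^{A_i}_{A,x})
\overset{1}{\le}\pi(F^{A_i}_{A',x})
\overset{2}{<}\pi(F_{A',x+\one})
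\overset{3}{\le}\pi(F^a_{A,x+\one})
\overset{4}{<}\pi(F_{A,x+2\cdot\one})=f_A(x+2\cdot\one).
\]
Steps $1$ and $3$ use~\eqref{eq:mono}. Step $2$ uses $A_i\notin\Piv(A',x)$, and step $4$ uses $a\notin\Piv(A,x+\one)$.
\end{proof}

\textbf{Putting Things Together.} Choose $(A,x)\in L^R\times[q]^R$ uniformly. The hypotheses of Claim~\ref{cl:flat} can fail in three ways.
\begin{itemize}
\item $A\notin\cW_x$. This has probability at most $1/10+1/5$, by Claim~\ref{cl:good} and Lemma~\ref{lem:exchange}.
\item $x+\one\notin[q]^R$. This has probability at most $R/q\le1/64$.
\item $x+\one\in[q]^R$ and $(A,x+\one)$ is bad. This has probability at most $1/10$, by Claim~\ref{cl:good}.
\end{itemize}
These probabilities sum to less than $1/2$. So for some $A$, more than half of the points of $[q]^R$ are flat for $f_A$. This contradicts Lemma~\ref{lem:grid}, and hence $\Opt_0>\beta T/10$.

\subsection{Proof of Theorem~\ref{thm:fas-redn}}

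It remains to protect the profiles. Replace each profile by $T+1$ copies, and each arc by all arcs between the copies of its endpoints. Let $I$ be the resulting digraph. A cycle in $I$ projects to a closed walk in $D$, so $\Opt(I)\le\Opt_0\le T$. An optimal feedback vertex set of $I$ therefore spares a copy of every profile, and so the tests it contains make $D$ acyclic. Thus $\Opt(I)=\Opt_0$. There are $(MR)^{O(R)}$ profiles and tests, which gives the running time.

For \fas\ we use the standard splitting. Replace each vertex $v$ of $I$ by an arc $v^-\to v^+$, and each arc $u\to v$ by $u^+\to v^-$. Every cycle through $u^+\to v^-$ also uses $v^-\to v^+$. So some optimal feedback arc set uses only arcs of the form $v^-\to v^+$, and the optimum is unchanged. \qed

\section{Hardness for \vmc}

\begin{theorem}\label{thm:vmc-redn}
Theorem~\ref{thm:fas-redn} also holds for \vmc, whether or not terminals may be deleted.
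\end{theorem}
\begin{proof}
We may assume $|L|\ge40R^2$. To arrange this, replace each element by $40R^2$ copies, both in $L$ and in every $U_b$. The copies of $S$ have the same $\vol$ and $\hit$ as $S$. A set of copies projects to a set with the same $\hit$ and no smaller volume, so the soundness hypothesis is preserved as well.

Write $\{A\}$ for the set of entries of a tuple $A$. The graph is described in Figure~\ref{fig:vmc}. Let $T$ be the number of tests, and let $\Opt_0\le T$ be the least number of tests whose deletion separates all terminal pairs.

\begin{figure}[ht!]
\begin{mdframed}
\textbf{Vertex Set.} There is a \emph{terminal} for every nonempty $F\subseteq L$ with $|F|\le R+1$, and a \emph{test} for every $(A,b)\in L^R\times B$.

\textbf{Edge Set.} The test $(A,b)$ is adjacent to $\{A\}$, and to $\{A\}\cup\{a\}$ for every $a\in U_b$.

\textbf{Terminal Pairs.} All pairs $F,F'$ with $F\cap F'=\emptyset$.
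\end{mdframed}
\caption{The \vmc\ instance}\label{fig:vmc}
\end{figure}

\textbf{Completeness.} Delete $(A,b)$ if $U_b$ meets $S$ or $\{A\}$ misses $S$. This is at most a $\hit(S)+e^{-R\cdot\vol(S)}$ fraction of the tests. All neighbors of a surviving test have the same nonempty intersection with $S$. So two terminals that remain connected cannot be disjoint.

\textbf{Soundness.} Suppose that at most $\beta T/10$ tests are deleted. Let $\Piv(A)$ be the set of $a$ for which $\{A\}$ and $\{A\}\cup\{a\}$ now lie in different components. If $U_b$ meets $\Piv(A)$, then $(A,b)$ was deleted. So at least $9/10$ of the tuples are good, and the family $\cW$ of Lemma~\ref{lem:exchange} is nonempty.

Fix $A^{(0)}\in\cW$. For $i=1,\dots,R$, given $A=A^{(i-1)}\in\cW$, choose $a$ with
\[
A^{i\to a}\in\cW,\qquad A_i\notin\Piv(A^{i\to a}),\qquad a\notin\Piv(A),\qquad a\notin\{A^{(0)}\}.
\]
The first two conditions hold on a set of volume at least $1/(20R)$. The last two exclude volume at most $\delta+R/|L|<1/(20R)$, so such an $a$ exists. Put $A^{(i)}=A^{i\to a}$. Both $\{A\}$ and $\{A^{(i)}\}$ are connected to the terminal
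\[
\{A\}\cup\{a\}=\{A^{(i)}\}\cup\{A_i\}.
\]
After $R$ steps, $\{A^{(0)}\}$ is connected to the disjoint set $\{A^{(R)}\}$. So the deleted tests are not a multicut, and $\Opt_0>\beta T/10$.

\textbf{Cleaning Up.} Replace each terminal by $T+1$ copies, which inherit its edges and its terminal pairs. Paths in the new graph project to walks in the old one, and a solution of size at most $T$ spares a copy of every terminal. So the new optimum equals $\Opt_0$, whether or not terminals may be deleted.
\end{proof}

\section{Proofs of Theorems~\ref{thm:fas}, \ref{thm:vmc} and~\ref{thm:redn}}

\begin{proof}[Proof of Theorem~\ref{thm:redn}]
Let $\theta=1/\lceil8/\epsilon\rceil$. Let $K$ be the least power of $16^{1/\theta}$ with $K^\theta\ge\log N$, and let $R=K\log K$. Apply Theorem~\ref{thm:amp} to $H$, and then apply Theorem~\ref{thm:fas-redn} or Theorem~\ref{thm:vmc-redn}. Output the resulting instance $I$ and $\tau:=2K^{\theta-1}T$.

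\textbf{Size.} The hitting system has size $M=N^{O(\log K)}$. For large $N$, the logarithm of the running time, and hence also $\log n$, is at most
\[
O(R\log(MR))=O(K\log^2K\cdot\log N)\le K^{1+2\theta}=O\big((\log N)^{1/\theta+2}\big).
\]
So we can take $C=1/\theta+2$, which depends only on $\epsilon$.

\textbf{The Gap.} In the YES case, $\Opt(I)\le(K^{\theta-1}+e^{-R/K})T\le\tau$. For the NO case, note that $\delta\ge K^{-3}$ for large $N$. By Theorem~\ref{thm:amp}, every set of volume at least $\delta$ is then met with probability at least $\beta:=K^{-4\theta}$. Hence, for large $N$,
\[
\frac{\Opt(I)}{\tau}\ >\ \frac{K^{1-5\theta}}{20}\ \ge\ K^{1-6\theta}\ \ge\ K^{(1+2\theta)(1-8\theta)}\ \ge\ (\log n)^{1-\epsilon}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:fas} and~\ref{thm:vmc}]
Suppose one of the three problems has a polynomial time $(\log n)^{1-\epsilon}$-approximation. We may assume $\epsilon<1$. Let $C$ be given by Theorem~\ref{thm:redn}.

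Fix $\zeta>0$, and take $d,s_0,c_0$ from Theorem~\ref{thm:khot}. Choose rationals $s_0<s<c\le c_0$ and $0<\gamma\le(s-s_0)/(2d)$. We claim that Khot's hypergraphs are instances of $\gap(1/2,1/2+\gamma,c,s)$. The YES case is immediate. For the NO case we use sub-sampling, as in the comparison of biases in~\cite{GL22}. Sets of size at most $|V|/2$ have value at most $s_0$. If $|V|/2<|Y|\le(1/2+\gamma)|V|$, then a random subset of $Y$ of size $|V|/2$ omits each vertex of $Y$ with probability at most $2\gamma$. So it loses each hyperedge inside $Y$ with probability at most $2d\gamma$, and $\Val(Y)\le s_0+2d\gamma\le s$.

For a formula of size $m$ we have $\log N=O(m^\zeta)$. We run the approximation algorithm on the instance from Theorem~\ref{thm:redn}, and accept if its solution has size at most $(\log n)^{1-\epsilon}\tau$. This decides SAT with bounded error in time $2^{O(m^{C\zeta})}$. Since $C$ does not depend on $\zeta$, and $\zeta$ is arbitrary, we get $\mathsf{NP}\subseteq\bigcap_{\zeta>0}\mathsf{BPTIME}(2^{n^\zeta})$.
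\end{proof}

\part{Appendix}
\appendix

\section{Proof of Lemma~\ref{lem:iso}}\label{app:iso}

We follow the semigroup method of Ledoux~\cite{Led94}. For $\rho\in[0,1)$, a $\rho$-correlated copy $P'$ of $P$ keeps the status of each element with probability $\rho$ and resamples it otherwise, independently across elements. Let $T_\rho$ be the associated averaging operator. Write $D_ag(P)=g(P\cup\{a\})-g(P\setminus\{a\})$, which lies in $\{0,1\}$.

Expand $g=\sum_{J\subseteq L}\hat g(J)\phi_J$ in the orthonormal basis $\phi_J(P)=\prod_{a\in J}(1_{a\in P}-p)/\sqrt{p(1-p)}$. Then $T_\rho\phi_J=\rho^{|J|}\phi_J$ and $\sqrt{p(1-p)}\,D_ag=\sum_{J\ni a}\hat g(J)\phi_{J\setminus\{a\}}$. Hence
\[
p(1-p)\sum_{a\in L}\Ex\big[D_ag\cdot T_\rho D_ag\big]=\sum_{J\ne\emptyset}|J|\,\rho^{|J|-1}\hat g(J)^2 .
\]
The right side integrates over $\rho\in[0,1)$ to $\Var[g]$. On the left, $D_ag\cdot T_\rho D_ag$ does not depend on whether $a\in P$, so the factor $1-p$ can be replaced by the indicator of $a\notin P$ inside the expectation. Also, $a\in\partial g(P)$ exactly when $a\notin P$ and $D_ag(P)=1$. Therefore
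\begin{equation}\label{eq:var}
\Var[g]=\int_0^1\Ex_P\Big[\,p\sum_{a\in\partial g(P)}T_\rho D_ag(P)\Big]\,d\rho .
\end{equation}

Fix $P$ and $\rho$. The coordinates of $P'$ are independent, and each $a\notin P$ lies in $P'$ with probability $r=(1-\rho)p$. For such $a$, the covariance of $g(P')$ and $1_{a\in P'}$ is $r(1-r)\,T_\rho D_ag(P)$. Summing over $a\in\partial g(P)$, and using Cauchy--Schwarz with $\Var[g(P')]\le1/4$,
\[
r(1-r)\sum_{a\in\partial g(P)}T_\rho D_ag(P)=\mathrm{Cov}\big(g(P'),\,|P'\cap\partial g(P)|\big)\le\frac12\sqrt{r(1-r)\,|\partial g(P)|}.
\]
Since $1-r\ge1-p$, the quantity inside the expectation in~\eqref{eq:var} is at most
\[
\sqrt{\frac p{1-p}}\cdot\frac{\sqrt{|\partial g(P)|}}{2\sqrt{1-\rho}} .
\]
The lemma follows because $\int_0^1\frac{d\rho}{2\sqrt{1-\rho}}=1$. \qed

\section{Proof of Corollary~\ref{cor:qp}}

In an edge weighted graph, let $\mathsf{cut}(Y)$ denote the weight of the edges leaving $Y$.

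\begin{theorem}[{\cite[Lemma 3]{Bon26}, from~\cite{OAI26b}}]\label{thm:usc}
Let $\eta=1/40000$. For every fixed integer $h\ge1$, a polynomial time reduction maps each 3-CNF formula to a graph on $\nu\ge2$ vertices, with nonnegative rational edge weights of total at most a constant $W=W(h)$, such that:
\begin{itemize}
\item If the formula is satisfiable, some $Y$ with $\eta\nu\le|Y|\le\nu/2$ has $\mathsf{cut}(Y)\le1$.
\item Otherwise, every $Y$ has $\mathsf{cut}(Y)\ge h\,|Y|(\nu-|Y|)/\nu^2$.
\end{itemize}
\end{theorem}

We turn this graph into constantly many instances of \gap. Take $h=80/\eta$. Merge any parallel edges, and round each edge weight up to a multiple of $\nu^{-2}$. The total weight $W'$ is now at most $W+1$. The cut in the satisfiable case has weight at most $2$, and the bound in the unsatisfiable case still holds. Put $\Gamma=\lceil16(W+1)/\eta\rceil$ and $\lambda=(\Gamma-2W')/\nu>0$.

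\textbf{The Hypergraph.} Give each vertex $v$ the weight $w(v)=\deg(v)+\lambda$, where $\deg$ is the weighted degree. Each edge becomes a hyperedge of twice its weight, and each singleton $\{v\}$ becomes a hyperedge of weight $\lambda$. Scaling by $\nu^3$ turns these numbers into polynomially bounded integer weights and multiplicities. We compute with the unscaled numbers.

The vertices and the hyperedges each have total weight $\Gamma$. For every $Y$,
\begin{equation}\label{eq:cut}
\Gamma\cdot\Val(Y)=w(Y)-\mathsf{cut}(Y)
\qquad\text{and}\qquad
\left|\frac{w(Y)}\Gamma-\frac{|Y|}\nu\right|\le\frac{2W'}\Gamma\le\frac\eta4 .
\end{equation}
For each integer $j\in[3\eta\Gamma/4,\ 3\Gamma/5]$, regard this hypergraph as an input to
\[
\Pi_j:=\gap\left(\frac j\Gamma,\ \frac{j+1}\Gamma,\ \frac{j-3}\Gamma,\ \frac{j-4}\Gamma\right).
\]
These parameters are valid because $\eta\Gamma\ge16$, and they do not depend on the formula.

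\textbf{Completeness.} If the formula is satisfiable, take $Y$ from Theorem~\ref{thm:usc} and let $j=\lceil w(Y)\rceil$. By~\eqref{eq:cut}, $j$ lies in the stated range and $\Gamma\cdot\Val(Y)\ge j-3$. So the hypergraph is a YES instance of $\Pi_j$.

\textbf{Soundness.} If the formula is unsatisfiable, the hypergraph is a NO instance of every $\Pi_j$. Indeed, suppose that $w(Y)\le j+1$ and $\Gamma\cdot\Val(Y)>j-4$. Then $w(Y)>j-4\ge\eta\Gamma/2$, and~\eqref{eq:cut} gives $\eta/4\le|Y|/\nu\le3/4$. So $\mathsf{cut}(Y)\ge h\eta/16=5$, and $\Gamma\cdot\Val(Y)\le j-4$, a contradiction.

By Theorem~\ref{thm:redn}, a deterministic polynomial time $(\log n)^{1-\epsilon}$-approximation for any of our three problems solves each $\Pi_j$ in quasi-polynomial time. Accepting when at least one answer is YES then decides 3-SAT in time $2^{\mathrm{polylog}(n)}$. \qed

\end{document}
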